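\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}
\newcommand{\0}{\emptyset}
\newcommand{\sm}{\setminus}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[A hereditarily equivalent continuum of positive span]{A hereditarily equivalent continuum\\of positive span}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hoehn and Oversteegen proved that a non-degenerate plane continuum which is homeomorphic to all of its non-degenerate subcontinua is an arc or a pseudo-arc.  We construct a third continuum with this property in $\mathbb{R}^3$.  It is also homogeneous, so the pseudo-arc is not the only non-degenerate homogeneous tree-like continuum.
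\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

All spaces below are metric, and all \emph{maps} are continuous.  A \emph{continuum} is a non-empty compact connected space; it is \emph{non-degenerate} unless it is a single point.  We write $d$ for metrics, including the supremum distance between maps, $N_\e(S)$ for the open $\e$-neighborhood of a set $S$, and $\pi_1,\pi_2$ for the projections of a product of two spaces.  A subset of such a product is \emph{full} if it projects onto both factors.

A continuum is called \emph{hereditarily equivalent} when all of its non-degenerate subcontinua are homeomorphic to it, and \emph{homogeneous} when its homeomorphism group acts transitively.  It is \emph{hereditarily indecomposable} if any two of its subcontinua which meet are nested, and \emph{arc-like} (\emph{tree-like}) if it admits maps to an arc (to trees) with arbitrarily small fibers.  Following Lelek \cite{lelek64}, a continuum $X$ has \emph{positive span} if some continuum in $X \times X$ has equal projections and misses the diagonal.  No arc-like continuum has positive span.

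In 1921 Mazurkiewicz \cite{mazurkiewicz21} asked whether hereditary equivalence characterizes the arc.  Moise \cite{moise48} showed in 1948 that the pseudo-arc is a second example.  Bing proved that the pseudo-arc is homogeneous \cite{bing48}, and that it is characterized by being hereditarily indecomposable and arc-like \cite{bing51}.  Any further non-degenerate example must be hereditarily indecomposable, by Henderson \cite{henderson60}, and tree-like, by Cook \cite{cook70}.  Hoehn and Oversteegen \cite{HO20} proved that there is no further example in the plane, and left open whether there is one in $\mathbb{R}^3$.  Other examples are known if one drops metrizability (see \cite{BS17}), or asks only that a generic subcontinuum be homeomorphic to the whole space \cite{RSV24}.

A parallel problem asks whether each non-degenerate homogeneous tree-like continuum is a pseudo-arc.  A homogeneous continuum is tree-like exactly when it is hereditarily indecomposable (Rogers \cite{rogers82}, Krupski and Prajs \cite{KP90}; see \cite{BPSS26} for a recent extension of Rogers' theorem).  Here too the answer is positive in the plane, by Hoehn and Oversteegen \cite{HO16}.  Hereditarily indecomposable tree-like continua of positive span go back to Ingram \cite{ingram79}, but to our knowledge none was known to be hereditarily equivalent or homogeneous.

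Our main result settles both problems with one example.

\begin{thm}
\label{thm:main}
There is a non-degenerate tree-like continuum $X \subset \mathbb{R}^3$ such that:
\begin{enumerate}
\item for each non-degenerate subcontinuum $L$ of $X$, each $x \in X$ and each $y \in L$, there is a homeomorphism of $X$ onto $L$ taking $x$ to $y$;
\item some full continuum in $X \times X$ misses the diagonal.
\end{enumerate}
In particular $X$ is hereditarily equivalent and homogeneous, and it is neither an arc nor a pseudo-arc.
\end{thm}

Thus the classification in \cite{HO20} fails in every Euclidean space of dimension greater than two.  We do not know how many hereditarily equivalent continua there are.

We obtain $X$ as a generic inverse limit.  This method was applied to the pseudo-arc by Irwin and Solecki \cite{IS06}, and we use it in the approximate form of Kubi\'{s} \cite{kubis12} and Barto\v{s} and Kubi\'{s} \cite{BK22}.  The terms of our inverse sequence are topological analogues of the continuous products of probability theory \cite{tsirelson04}, and its first term is modelled on the hierarchical construction of a black noise by Tsirelson and Vershik \cite{TV98}.  No results from these five papers are needed in the proofs.

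\section{Splice spaces}
\label{sec:splice}

In a hereditarily indecomposable continuum, the subcontinua containing a given point form a chain.  We will approximate $X$ by contractible spaces in which a distinguished family of subcontinua, the cylinders, behaves in this way.  One may think of a point of such a space as a record of events over an interval of time, and of $x *_t y$ as the record which follows $x$ until time $t$ and $y$ afterwards.

\begin{defn}[splice space]
\label{defn:splice}
A \emph{splice space} is a non-empty compact space $E$, together with an interval $[t_-,t_+]$ of \emph{times} and a map $(x,t,y) \mapsto x *_t y$ from $E \times [t_-,t_+] \times E$ to $E$, such that
\[ x *_{t_-} y = y, \qquad x *_{t_+} y = x, \qquad x *_t x = x, \]
and, for $s \leq t$,
\begin{gather*}
(x *_t y) *_s z = x *_s z, \qquad x *_t (y *_s z) = x *_t z, \\
(x *_s y) *_t z = x *_s (y *_t z) .
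\end{gather*}
The set $[x]_t = \{x *_t y: y \in E\}$ is called a \emph{cylinder} of time $t$, or a \emph{$t$-cylinder}.  We also require that $[x]_s \neq [x]_t$ for $s \neq t$.
\end{defn}

The following facts are immediate from the definition.  We have $y \in [x]_t$ if and only if $x *_t y = y$.  For each $t$ the $t$-cylinders partition $E$.  As $t$ increases, $[x]_t$ shrinks continuously from $E$ to $\{x\}$, so cylinders which meet are nested.  The cylinders form a compact family in the Hausdorff metric, and the time is a continuous function on this family.  The space $E$ is contractible, hence a continuum.

The product $E \times E'$ of two splice spaces is a splice space, with the times of $E'$ translated so as to follow those of $E$.  Here $(x,x') *_t (y,y')$ is $(x *_t y, y')$ if $t$ is a time of $E$, and $(x, x' *_t y')$ if $t$ is a time of $E'$.  The order of the factors matters: the cylinders are the sets $P \times E'$ and $\{x\} \times P'$, where $P$ and $P'$ are cylinders of $E$ and $E'$.

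Given $o \in E$ and $s \leq t$, the \emph{segment} $E[s,t] = \{o *_s (x *_t o): x \in E\}$ is a splice space with times $[s,t]$, and different choices of $o$ give canonically identified segments.  We put $E_{\leq t} = E[t_-,t]$ and $E_{\geq t} = E[t,t_+]$.  The map $(x,y) \mapsto x *_t y$ identifies $E_{\leq t} \times E_{\geq t}$ with $E$.  In particular each $t$-cylinder is a splice space, namely a copy of $E_{\geq t}$.  We rescale intervals of times when convenient.

The maps $x \mapsto p *_s (x *_t q)$, where $p,q \in E$ and $s \leq t$, are equicontinuous.  Replacing $d(x,x')$ by the supremum of the distances between the images of $x$ and $x'$ under these maps, we may and do assume that
\begin{equation}
\label{eq:metric}
d(x *_t y, x' *_t y) \leq d(x,x') \quad \textrm{and} \quad d(y *_t x, y *_t x') \leq d(x,x') .
\end{equation}
Products carry the maximum metric unless we say otherwise.

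A map $f: A \to C$ of splice spaces is \emph{cylindrical} if it takes each cylinder onto a cylinder.  Since $f([x]_t)$ depends continuously on $t$, every cylinder $Q$ with $f(x) \in Q \subseteq f(A)$ is then the image of a cylinder containing $x$.

\begin{defn}[tame map]
\label{defn:tame}
Let $f: A \to C$ be cylindrical and let $t$ be a time of $A$.  We say that $f$ \emph{waits until $t$} if the images of all $t$-cylinders have a common point.  We say that $f$ \emph{copies until $t$} if there is an increasing homeomorphism $\theta$ from $[t_-,t]$ onto an initial interval of the times of $f(A)$ such that, for each $s \leq t$, $P \mapsto f(P)$ is a bijection from the $s$-cylinders of $A$ to the $\theta(s)$-cylinders of $f(A)$.

Constant maps are \emph{tame of rank $0$}.  For an ordinal $\rho > 0$, a cylindrical map $f$ is \emph{tame of rank at most $\rho$} if there is a time $t$ such that $f$ waits or copies until $t$, and the restriction of $f$ to each $t$-cylinder is tame of rank less than $\rho$.  When $\rho$ is least possible, we call such a $t$ a \emph{step time} of $f$.
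\end{defn}

A map which waits (copies) until $t$ also waits (copies) until any earlier time.  A homeomorphism which copies until the last time will be called an \emph{isomorphism}.  Isomorphisms, their inverses, and inclusions of cylinders are tame.

\begin{lem}
\label{lem:tame}
Tame maps have the following properties.
\begin{enumerate}[label=(\alph*)]
\item The restriction of a tame map to a cylinder is tame, of no greater rank.  A composition of tame maps is tame.
\item Let $h: G \times D \to B$ be a map such that the maps $h(c,\cdot)$, $c \in G$, are tame and their images have a common point.  Then $h$ is tame.
\item Let $k: G' \to G$ be a tame surjection, and let $h: G' \times D \to A$ be a map such that each $h(c,\cdot)$ is a tame surjection.  Then $(c,x) \mapsto (k(c),h(c,x))$ is a tame surjection of $G' \times D$ onto $G \times A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first statement follows by induction on the rank.  For a composition $g \circ f$ we may then assume that $f$ is onto, and we use induction on the pair of ranks, ordered coordinatewise.  If neither map is constant, let $t$ and $u$ be step times of $f$ and $g$.  If $f$ waits until $t$, then so does $g \circ f$, and we put $s = t$.  If $f$ copies until $t$, define $s \leq t$ by $\theta(s) = \min\{\theta(t),u\}$; then $g \circ f$ waits or copies until $s$, according as $g$ waits or copies.  In both cases, for each $s$-cylinder $P$ at least one of $f|_P$ and $g|_{f(P)}$ has smaller rank than before, so $(g \circ f)|_P$ is tame.

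(b) For a cylinder $P$ of $G$, the cylinders $h(\{c\} \times D)$, $c \in P$, form a compact nested family, so their union is one of them.  Hence $h$ is cylindrical.  It waits until the last time of $G$.

(c) The map $(c,x) \mapsto (c,h(c,x))$ is cylindrical and copies until the last time of $G'$, so it is tame.  It remains to see that $k \times \id_A$ is tame for every tame $k$.  For constant $k$ this follows from (b).  Otherwise $k \times \id_A$ waits or copies until a step time of $k$, and we use induction on the rank of $k$.
\end{proof}

In particular, both projections of a product are tame, and so is each map $x \mapsto p *_t x$.

Let $g$ be a map of a continuum $Y$ onto a splice space $C$.  We call $g$ \emph{cylinder-confluent} if, for each cylinder $Q$ of $C$, every component of $g^{-1}(Q)$ is mapped onto $Q$.  Equivalently, for each $y \in Y$ and each time $t$, some continuum containing $y$ is mapped onto $[g(y)]_t$.  By taking Hausdorff limits, it is enough to check this for a dense set of times.  Tame surjections are cylinder-confluent.  For maps $f: A \to C$ and $g: Y \to C$ we write
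\[ \Phi(f,g) = \{(a,y) \in A \times Y: f(a) = g(y)\} .\]

\begin{lem}
\label{lem:pullback}
If $f: A \to C$ is a tame surjection and $g: Y \to C$ is cylinder-confluent, then $\Phi(f,g)$ is a continuum.
\end{lem}

\begin{proof}
We use induction on the rank of $f$.  If $f$ is constant, then $\Phi(f,g) = A \times Y$.  Otherwise let $t$ be a step time and write $A = G \times A'$ with $G = A_{\leq t}$.  For $c \in G$ put $f_c = f(c,\cdot)$ and $C_c = f_c(A')$.  If $K$ is a component of $g^{-1}(C_c)$, then $g|_K: K \to C_c$ is cylinder-confluent, so by induction $\Phi_{c,K} = \{c\} \times \Phi(f_c,g|_K)$ is connected.  These sets partition $\Phi(f,g)$.  Suppose that $\Phi(f,g)$ is the union of disjoint closed sets $\Phi'$ and $\Phi''$.

If $f$ copies until $t$, then the sets $C_c$ partition $C$, so all points of $\Phi(f,g)$ over a given $y \in Y$ lie in a single $\Phi_{c,K}$.  Thus the projections of $\Phi'$ and $\Phi''$ are disjoint closed sets covering $Y$, and one of them is empty.

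Suppose $f$ waits until $t$, and let $p$ lie in every $C_c$.  Let $G'$ be the set of those $c$ for which all the sets $\Phi_{c,K}$ lie in $\Phi'$.  The largest of the cylinders $C_c$ is $C$, and its preimage $Y$ has only one component.  So we may assume that $G' \neq \0$.  The set $G'$ is open, since its complement is the projection of $\Phi''$.  To see that it is closed, let $c_n \to c$ with $c_n \in G'$, and let $K$ be a component of $g^{-1}(C_c)$.  Choose $y \in K$ and $a_n \in A'$ with $g(y) = p = f(c_n,a_n)$.  The points $(c_n,a_n,y)$ lie in $\Phi'$ and accumulate at a point of $\Phi_{c,K}$, so $\Phi_{c,K} \subseteq \Phi'$.  Hence $G' = G$ and $\Phi'' = \0$.
\end{proof}

\section{The model space}
\label{sec:model}

The positive span of $X$ will come from the first term of the inverse sequence.  In this section we prove the following.

\begin{thm}
\label{thm:model}
There are a splice space $\Omega$ and a full continuum $Z \subset \Omega \times \Omega$, disjoint from the diagonal, such that $(f \times f)^{-1}(Z)$ is a continuum for every tame surjection $f: A \to \Omega$.
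\end{thm}

A point of $\Omega$ will carry a value in an annulus, computed from four earlier values and a real parameter.  Each of these four values is computed in the same way, and so on.  Changing a single input changes the output by at most half as much, and this makes splicing continuous.  On the other hand, if all four inputs of two points are far apart, then the two parameters can sweep through their whole range while the outputs stay far apart.

Let $Y = (\mathbb{R}/2\mathbb{Z}) \times [0,1]$, which has diameter $1$, and let
\[ F = \{(y,y') \in Y \times Y: d(y,y') = 1\} .\]
The pairs with antipodal first coordinates form a full continuum, and $F$ is the union of this continuum and two tori which meet it.  So $F$ is a full continuum.

On $Y^4$ consider the metric $\bar{d}(b,b') = \frac{1}{4} \sum_{j=1}^4 d(b_j,b'_j)$, and choose $b^0,\ldots,b^m$, with $m \geq 1$, so that every point of $Y^4$ is within $\frac{1}{4}$ of one of them.  Let $J = [0,2m+1]$ and $J_i = [2i,2i+1]$.  For $b \in Y^4$ and $p \in J_i$, let $\psi(b,p)$ be the point of $[0,1]$ nearest to $2\bar{d}(b,b^i) - \frac{1}{2}$.  Extend $\psi(b,\cdot)$ affinely over the gaps between the intervals $J_i$.  Define $\varphi: Y^4 \times J \to Y$ by $\varphi(b,p) = (p \bmod 2, \psi(b,p))$.  Then
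\begin{equation}
\label{eq:half}
d(\varphi(b,p),\varphi(b',p)) \leq \tfrac{1}{2} \sum_{j=1}^4 d(b_j,b'_j) .
\end{equation}

Suppose that $(b_j,b'_j) \in F$ for all $j$, that is, $\bar{d}(b,b') = 1$.  Let $R(b,b') \subset J \times J$ be the union of the two line segments $|p - p'| = 1$ and of those squares $J_i \times J_i$ for which $|\psi(b,2i) - \psi(b',2i)| = 1$.  At least one square occurs, since $\bar{d}(b,b^i) \leq \frac{1}{4}$ implies $\bar{d}(b',b^i) \geq \frac{3}{4}$.  Each square meets both line segments.  Hence $R(b,b')$ is a full continuum, and by construction
\begin{equation}
\label{eq:far}
(\varphi(b,p),\varphi(b',p')) \in F \quad \textrm{for all } (p,p') \in R(b,b') .
\end{equation}

To each finite word $w$ in the letters $1,2,3,4$ we assign closed intervals $T_w$ and $I_w$.  Start with $T_\0 = [0,1]$, and divide each $T_w$ into five equal parts, called $T_{w1},T_{w2},T_{w3},T_{w4},I_w$ from left to right.  The intervals $I_w$ have disjoint interiors and cover almost all of $[0,1]$.  Let $\Lambda$ be the set of measurable functions $u: [0,1] \to [0,1]$, modulo null sets, with the weak$^*$ topology; it is compact and metrizable.  Let $u_w$ be the restriction of $u$ to $I_w$, and let $\Lambda_w$ be the space of these restrictions, so that $\Lambda = \prod_w \Lambda_w$.  Let $p(u_w) \in J$ be $2m+1$ times the mean value of $u_w$.

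\begin{defn}[the space $\Omega$]
\label{defn:omega}
Let $\Omega$ be the compact set of all $x = (u,(y_w)_w) \in \Lambda \times \prod_w Y$ such that, for every word $w$,
\begin{equation}
\label{eq:rec}
y_w = \varphi(b_w, p(u_w)), \quad \textrm{where } b_w = (y_{w1},y_{w2},y_{w3},y_{w4}) .
\end{equation}
Two points $x,x' \in \Omega$ \emph{agree on} a closed interval $T$ if $u = u'$ almost everywhere on $T$, and $y_w = y'_w$ whenever $T_w \subseteq T$.
\end{defn}

\begin{lem}
\label{lem:omega}
For $x,x' \in \Omega$ and $t \in [0,1]$ there is a unique point $x *_t x' \in \Omega$ which agrees with $x$ on $[0,t]$ and with $x'$ on $[t,1]$.  This operation makes $\Omega$ a splice space.
\end{lem}

\begin{proof}
We begin with an observation.  Suppose that $S$ is a finite set, that $u = u'$ almost everywhere on $T$, and that $y_w = y'_w$ whenever $T_w \subseteq T \sm S$.  Then $x$ and $x'$ agree on $T$.  Indeed, if $T_w \subseteq T$, then \eqref{eq:half} gives, for every $n$,
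\[ d(y_w,y'_w) \leq 2^{-n} \sum_{|v| = n} d(y_{wv},y'_{wv}) \leq 2^{-n} \cdot 2|S| .\]
In particular, two points which agree on each interval of a finite subdivision of $[0,1]$ are equal.  This gives uniqueness and, once existence is known, the identities in Definition \ref{defn:splice}.

The requirements on $x *_t x'$ prescribe its coordinate in $\Lambda$, and its coordinates in $Y$ except at the words $w$ with $t$ in the interior of $T_w$.  There is at most one such word of each length, and \eqref{eq:rec} holds at all other words.  Give the exceptional word of length $n$, if there is one, an arbitrary value, and compute the values at the shorter exceptional words from \eqref{eq:rec}.  A subsequential limit as $n \to \infty$ is the required point.  The same compactness argument shows that every $u \in \Lambda$ occurs in some point of $\Omega$.  Thus $\Omega \neq \0$, and $[x]_s \neq [x]_t$ for $s \neq t$.

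Finally, suppose that $(x_n,t_n,x'_n) \to (x,t,x')$ and $x_n *_{t_n} x'_n \to x''$.  Then $x''$ agrees with $x$ on $[0,s]$ for all $s < t$, and with $x'$ on $[s,1]$ for all $s > t$.  By the observation with $S = \{t\}$, we have $x'' = x *_t x'$.  So the operation has closed graph and is continuous.
\end{proof}

To define $Z$ we must lift the relations $R(b,b')$ from $J$ to $\Lambda_w$.  For a continuum $R$, let $\cM(R)$ be the space of maximal chains of subcontinua of $R$.  These chains are the order arcs from a singleton to $R$, and $\cM(R)$ is compact in the Hausdorff metric (see \cite{ENN81}).  We recall two standard facts, with their proofs.

First, $\cM(R)$ is connected.  If $\cA,\cB \in \cM(R)$ begin at the same point, then as $S$ runs through $\cA$, the chain $\{S' \in \cA: S' \subseteq S\} \cup \{S \cup S': S' \in \cB\}$ moves continuously from $\cB$ to $\cA$.  So the map of $\cM(R)$ onto $R$ which takes a chain to its initial point has connected fibers.

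Second, a map $\pi$ of $R$ onto an interval induces a map of $\cM(R)$ \emph{onto} $\cM(\pi(R))$.  Indeed, under a map of a continuum onto an interval, each closed subinterval is the image of a subcontinuum \cite{nadler92}.  Hence each finite chain of subintervals lifts to a chain of subcontinua, and the claim follows by compactness.

By a \emph{cylinder of $\Lambda_w$} we mean the set of functions which coincide with a given $u_w$ to the left of a given $t \in I_w$.  Its image under $p$ is an interval.  If we rescale both $I_w$ and $J$ to $[0,1]$, this interval is $[U(t),U(t)+1-t]$, where $U(t) = \int_0^t u_w$.  As $t$ varies these intervals form a maximal chain, and every maximal chain in $J$ arises from exactly one $u_w$.  We use this homeomorphism to identify $\Lambda_w$ with $\cM(J)$.  A cylinder of $\Lambda_w$ is then the set of chains which coincide with a given chain from a given member upward.

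For a full continuum $R \subseteq J \times J$, put
\[ \widetilde{R} = \{(\pi_1\cA,\pi_2\cA): \cA \in \cM(R)\} \subseteq \Lambda_w \times \Lambda_w .\]
Given $\cA \in \cM(R)$ and $S \in \cA$, the chains which coincide with $\cA$ from $S$ upward form a copy of $\cM(S)$.  We call the image of this set in $\widetilde{R}$ a \emph{piece} of $\widetilde{R}$.  By the two facts above, each piece is a continuum whose projections are cylinders of $\Lambda_w$, and $\widetilde{R}$ itself is a full piece.  Moreover:
\begin{enumerate}[label=(P)]
\item If $K$ is a piece, $z \in K$, $i \in \{1,2\}$, and $Q$ is a cylinder with $\pi_i(z) \in Q \subseteq \pi_i(K)$, then there is a piece $K'$ with $z \in K' \subseteq K$ and $\pi_i(K') = Q$.
\end{enumerate}
To see this, take one of the chains defining $K$ which yields $z$, and replace $S$ by a member $S' \subseteq S$ of this chain with $\pi_i(S') = p(Q)$.

If $R \subseteq R'$ are full continua, then $\widetilde{R} \subseteq \widetilde{R'}$, since extending a chain from $R$ up to $R'$ does not change its projections.  Also $R(c,c') \subseteq R(b,b')$ for all $(c,c')$ sufficiently close to $(b,b')$.  Hence the set of all $(b,b',z)$ with $\bar{d}(b,b') = 1$ and $z \in \widetilde{R}(b,b')$ is closed.  We now define
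\[ Z = \{(x,x') \in \Omega \times \Omega: (y_w,y'_w) \in F \textrm{ and } (u_w,u'_w) \in \widetilde{R}(b_w,b'_w) \textrm{ for all } w\} .\]
This is a closed set which misses the diagonal.

\begin{lem}
\label{lem:Z}
The set $Z$ is a full continuum.  It belongs to a family $\cK$ of subcontinua of $Z$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Both projections of each member of $\cK$ are cylinders.
\item Let $K \in \cK$, $z \in K$ and $i \in \{1,2\}$.  Let $Q$ be a cylinder with $\pi_i(z) \in Q \subseteq \pi_i(K)$, whose time is interior to some $I_v$.  Then there is $K' \in \cK$ with $z \in K' \subseteq K$ and $\pi_i(K') = Q$.
\end{enumerate}
\end{lem}

\begin{proof}
We will repeatedly use the following step.  Suppose that $K \subseteq P \times P'$ is a full continuum, and that $b_w,b'_w$ are continuous functions on $K$ with $\bar{d}(b_w,b'_w) = 1$.  Adjoin to each point of $K$ all pairs $(u_w,u'_w) \in \widetilde{R}(b_w,b'_w)$.  The result is a compact set lying over $K$ whose fibers are full continua, so it is a full continuum in $(P \times \Lambda_w) \times (P' \times \Lambda_w)$.  By \eqref{eq:far}, the values $y_w,y'_w$ computed from \eqref{eq:rec} satisfy $(y_w,y'_w) \in F$ on this continuum.  We call this step \emph{adjoining $w$}.

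Let $\Omega_n = \prod_{|w| = n} Y \times \prod_{|w| < n} \Lambda_w$.  Equation \eqref{eq:rec} defines maps $\Omega_{n+1} \to \Omega_n$, with inverse limit $\Omega$.  Start with $\prod_{|w| = n} F$ and adjoin all words of length less than $n$, longer words first.  We obtain a full continuum $Z_n \subseteq \Omega_n \times \Omega_n$.  Each $Z_{n+1}$ is mapped into $Z_n$, and the inverse limit is $Z$.  So $Z$ is a continuum, and it is full by compactness.

Now take $z \in Z$, a word $w$, and a piece $K_0$ of $\widetilde{R}(b_w,b'_w)$, where $b_w,b'_w$ are those of $z$.  Let $K(z,w,K_0)$ be the set of points of $Z$ whose two coordinates agree with those of $z$ on $[0,\min I_w]$, and for which $(u_w,u'_w) \in K_0$.  The part of $[0,1]$ to the right of $I_w$ consists of finitely many intervals $T_v$, each carrying a copy of $\Omega$, and of the intervals $I_v$ where $v$ is a proper initial subword of $w$.  A point of $\Omega$ which is prescribed on $[0,\min I_w]$ is determined by $u_w$, by a point in each of these copies of $\Omega$, and by these $u_v$, and all of these may be chosen freely.  In these coordinates $K(z,w,K_0)$ is obtained from $K_0 \times Z \times \cdots \times Z$ by adjoining the proper initial subwords of $w$, longer words first.  Hence it is a continuum, and its $i$-th projection consists of all points which agree with $\pi_i(z)$ on $[0,\min I_w]$ and have $u_w \in \pi_i(K_0)$.  By the observation in the proof of Lemma \ref{lem:omega}, this is a cylinder of $\Omega$ with time in $I_w$.

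Let $\cK$ consist of $Z$ and all the sets $K(z,w,K_0)$; then (i) holds.  In (ii), if $K \neq Z$ we may write $K = K(z,w,K_0)$ with the given point $z$, and then either $v = w$ or $I_v$ lies to the right of $I_w$.  Let $Q_v = \{u_v: x \in Q\}$, which is a cylinder of $\Lambda_v$.  Apply (P) to $Q_v$ and to the pair $(u_v,u'_v)$ of $z$, using the piece $K_0$ if $v = w$, and the piece $\widetilde{R}(b_v,b'_v)$ in all other cases.  If $K'_0$ is the resulting piece, then $K' = K(z,v,K'_0)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
The interiors of the intervals $I_v$ have dense union.  So by Lemma \ref{lem:Z}, $\pi_1|_K: K \to \pi_1(K)$ is cylinder-confluent for each $K \in \cK$.  Let $f: A \to \Omega$ be a tame surjection.  By Lemma \ref{lem:pullback}, whenever $K \in \cK$ and $P$ is a cylinder of $A$ with $f(P) = \pi_1(K)$, the set
\[ K_P = \{(a,x') \in P \times \Omega: (f(a),x') \in K\} \]
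is a continuum.  In particular $Z_A$ is a continuum.

We claim that $\pi_2: Z_A \to \Omega$ is cylinder-confluent.  Let $(a,x') \in Z_A$ and let $t$ be interior to some $I_v$.  Choose $K \in \cK$ containing $(f(a),x')$ with $\pi_2(K) = [x']_t$, and a cylinder $P$ containing $a$ with $f(P) = \pi_1(K)$.  Then $K_P$ is a subcontinuum of $Z_A$ which contains $(a,x')$ and projects onto $[x']_t$.  This proves the claim.  Since $(f \times f)^{-1}(Z)$ is homeomorphic to $\Phi(f,\pi_2|_{Z_A})$, a second application of Lemma \ref{lem:pullback} completes the proof.
\end{proof}

\section{Amalgamation}
\label{sec:amalgamation}

Let $\cS$ be the class of finite products of segments of $\Omega$.  It is closed under products and under passing to segments and cylinders.  By Lemma \ref{lem:tame}, each of its members is a tame image of some power $\Omega^n$.  \emph{From now on all splice spaces, whether given or constructed, belong to $\cS$.}

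Our goal in this section is an analogue of the mountain climbing theorem for tame surjections (Theorem \ref{thm:amalgam}).  We will solve the problem over each point of an initial segment, and then assemble finitely many of these solutions.  Lemma \ref{lem:junction} passes continuously from one solution to another, and Lemma \ref{lem:comb} ensures that we never have to deal with more than two solutions at once.

Fix a map $\lambda$ of $\Omega$ onto $[0,1]$.  For $r \in [0,1]$ and $\omega \in \Omega$, let $\sigma(r,\omega)$ be the point of $[-1,1]$ nearest to $4r - 3 + 2\lambda(\omega)$.  Then $\sigma(0,\cdot) \equiv -1$ and $\sigma(1,\cdot) \equiv 1$, and each function $\sigma(r,\cdot)$ takes at least one of the values $\pm 1$.  A map $h = (h^1,h^2): D \to A \times B$ is a \emph{tame pair} if $h^1$ and $h^2$ are tame.  Finitely many tame pairs can always be given a common domain, by taking the product of their domains and composing with the projections.

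\begin{lem}
\label{lem:junction}
Let $h_0,h_1: D \to A \times B$ be tame pairs with $h_0^i(D) \subseteq h_1^i(D)$ for $i = 1,2$.  Let $z_0 \in h_0(D)$ and $z_1 \in h_1(D)$.  Then there is a homotopy of tame pairs $H_r: \Omega \times D \to A \times B$, $r \in [0,1]$, such that:
\begin{enumerate}[label=(\roman*)]
\item $H_0(\omega,x) = h_0(x)$ and $H_1(\omega,x) = h_1(x)$;
\item $h_0^i(D) \subseteq H_r^i(\Omega \times D) \subseteq h_1^i(D)$ for $i = 1,2$;
\item each value of $H_r$ either is a value of $h_0$, or differs from some value of $h_1$ by at most $d(z_0^i,z_1^i)$ in the $i$-th coordinate for $i = 1,2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $D$ is non-degenerate, with times $[0,1]$.  Write $z_0 = h_0(x_0)$ and $z_1 = h_1(x_1)$.  For $0 \leq s \leq 1$ let $\ell_i(s)$ be the time of the cylinder $h_1^i([x_1]_{1-s})$.  Define tame pairs $g_s: D \to A \times B$ by
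\[ g_s^i(x) = \begin{cases}
h_0^i(x_0 *_{1+s} x) & \textrm{if } -1 \leq s \leq 0, \\
z_0^i *_{\ell_i(s)} h_1^i(x_1 *_{1-s} x) & \textrm{if } 0 \leq s \leq 1.
\end{cases} \]
Both formulas give $z_0^i$ when $s = 0$, so $g_s(x)$ is continuous in $(s,x)$.  We have $g_{-1} = h_0$, and $g_1 = h_1$ because $z_0^i$ belongs to the $\ell_i(1)$-cylinder $h_1^i(D)$.  For all $s$ we have $z_0^i \in g_s^i(D) \subseteq h_1^i(D)$.  For $s \geq 0$ the point $v = h_1^i(x_1 *_{1-s} x)$ satisfies $v = z_1^i *_{\ell_i(s)} v$, so $d(g_s^i(x),v) \leq d(z_0^i,z_1^i)$ by \eqref{eq:metric}.

Put $H_r(\omega,x) = g_{\sigma(r,\omega)}(x)$.  This is a tame pair by Lemma \ref{lem:tame}(b).  Properties (i) and (iii) are clear, and (ii) holds because $\sigma(r,\cdot)$ takes one of the values $\pm 1$.
\end{proof}

The next lemma forces any continuum which crosses from one set of $t$-cylinders to another to contain a point with prescribed behavior after time $t$.

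\begin{lem}
\label{lem:barrier}
Let $o \in E$, let $t$ be a time of $E$, and let $\beta: E \to [0,1]$ be a map which is constant on each $t$-cylinder.  Then there are a tame surjection $k: E' \to E$, a point $o' \in E'$ and a map $\chi: E' \to [-1,1]$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\chi(x) = -1$ if $\beta(k(x)) = 0$, and $\chi(x) = 1$ if $\beta(k(x)) = 1$;
\item $k(x) = k(x) *_t o$ if $|\chi(x)| \leq \frac{1}{2}$;
\item for each time $s$ of $E$ there is a time $s'$ of $E'$ with $k(x *_{s'} o') = k(x) *_s o$ for all $x \in E'$.
\end{enumerate}
\end{lem}

\begin{proof}
Form the segments of $E$ using $o$.  Let $E' = E_{\leq t} \times \Omega \times E_{\geq t}$, and let $o' = (o,\omega_0,o)$ for some $\omega_0 \in \Omega$.  Choose a map $\tau: [-1,1] \to [t,t_+]$ with $\tau(\pm 1) = t$ and $\tau = t_+$ on $[-\frac{1}{2},\frac{1}{2}]$.  For $x = (c,\omega,y) \in E'$ put
\[ \chi(x) = \sigma(\beta(c),\omega), \qquad k(x) = c *_t (o *_{\tau(\chi(x))} y) .\]
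For fixed $c$, the map $(\omega,y) \mapsto o *_{\tau(\chi(x))} y$ is tame by Lemma \ref{lem:tame}(b).  It is onto $E_{\geq t}$, since $\chi(x) = \pm 1$ for some $\omega$.  So $k$ is a tame surjection by Lemma \ref{lem:tame}(c).  Properties (i) and (ii) are immediate.  For (iii), let $s'$ be the time corresponding to $s$ in the first factor of $E'$ if $s \leq t$, and in the last factor otherwise.  In the latter case we use the identity $o *_r (y *_s o) = (o *_r y) *_s o$, which holds for all $r$ and $s$.
\end{proof}

\begin{lem}
\label{lem:comb}
Let $U_1,\ldots,U_n$ be an open cover of a splice space $G$.  Then there are a tame surjection $k: G' \to G$ and an open cover $V_1,\ldots,V_n$ of $G'$ such that $k(V_l) \subseteq U_l$ for each $l$, and no point lies in three of the sets $V_l$.
\end{lem}

\begin{proof}
We may assume that $G$ is non-degenerate.  Fix $o \in G$, and $\eta > 0$ such that each set of diameter at most $3\eta$ lies in some $U_l$.  Choose times $t_- = t_0 < \cdots < t_M = t_+$ with $d(x *_{t_j} o, x *_{t_{j+1}} o) < \eta$ for all $x$ and $j$.  By compactness there are finitely many maps $\beta_i: G \to [0,1]$ such that any two points at distance at least $\eta$ are sent to $0$ and $1$ by one of them.

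We apply Lemma \ref{lem:barrier} once for each pair $(i,j)$ with $1 \leq j \leq M$.  Let $k$ be the composition of the surjections constructed so far, and $o'$ the distinguished point of its domain.  By (iii) of that lemma there is a time $t'_j$ with $k(x *_{t'_j} o') = k(x) *_{t_j} o$.  The next application uses $o'$, $t'_j$ and the function $x \mapsto \beta_i(k(x) *_{t_j} o)$.  At the end we have a tame surjection $k: G' \to G$ and maps $\chi_{ij}: G' \to [-1,1]$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\chi_{ij}(x) = -1$ if $\beta_i(k(x) *_{t_j} o) = 0$, and $\chi_{ij}(x) = 1$ if $\beta_i(k(x) *_{t_j} o) = 1$;
\item $k(x) = k(x) *_{t_j} o$ if $|\chi_{ij}(x)| \leq \frac{1}{2}$.
\end{enumerate}
Define $\kappa: G' \to [0,M]$ by
\[ \kappa(x) = \min \Big\{ M, \ \min_{i,j} \big( j - 1 + 2M|\chi_{ij}(x)| \big) \Big\} .\]

Let $K$ be a component of a level set $\kappa^{-1}(c)$, and let $j = \lceil c \rceil$.  We claim that $k(K)$ has diameter at most $3\eta$.  If $j \geq 1$, then $c > j-1$, so for each $i$ the function $\chi_{ij}$ has no zero on $K$, and hence has constant sign there.  By (a), the set $\{k(x) *_{t_j} o: x \in K\}$ has diameter at most $\eta$.  This is also true if $j = 0$.  It remains to check that $d(k(x), k(x) *_{t_j} o) < \eta$ for $x \in K$.  This is trivial if $j = M$.  Otherwise $c = l - 1 + 2M|\chi_{il}(x)|$ for some $i$ and $l$.  Then $l \leq j+1$ and $|\chi_{il}(x)| \leq \frac{1}{2}$, so by (b) we have $k(x) = k(x) *_{t_{j+1}} o$, which is within $\eta$ of $k(x) *_{t_j} o$.  This proves the claim.

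Let $G''$ be the quotient of $G'$ by the components of the level sets of $\kappa$.  This is a continuum which maps to $[0,M]$ with totally disconnected fibers, so $\dim G'' \leq 1$ by Hurewicz's theorem on dimension-lowering maps \cite{engelking78}.  For each $l$, the components contained in $k^{-1}(U_l)$ form an open subset of $G''$, and by the claim these sets cover $G''$.  Shrink them to an open cover with no point in three members, and take preimages in $G'$.
\end{proof}

\begin{thm}
\label{thm:amalgam}
Let $f: A \to C$ and $g: B \to C$ be tame surjections, let $z \in \Phi(f,g)$, and let $\e > 0$.  Then there is a tame pair $h: D \to A \times B$ such that $h^1$ and $h^2$ are onto, $h(D) \subseteq N_\e(\Phi(f,g))$, and $z \in N_\e(h(D))$.
\end{thm}

\begin{proof}
We use induction on the pair of ranks of $f$ and $g$.  If either is zero, then $C$ is a point and we take the identity of $A \times B$.  Otherwise, by symmetry, one of the following cases occurs.

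\emph{Case 1: $f$ waits until a step time $t$.}  Write $A = G \times A'$ with $G = A_{\leq t}$, and put $B' = B$ and $z = ((c_0,a_0),b_0)$.  Let $f_c = f(c,\cdot)$, and let $p$ be a common point of the cylinders $C_c = f_c(A')$.  Take a cylinder containing $b_0$ which $g$ maps onto $C_{c_0}$, and in it a point $q$ with $g(q) = p$.  For $c \in G$ let $Q_c$ be the largest cylinder containing $q$ with $g(Q_c) = C_c$, and let $g_c = g|_{Q_c}$.  Then $b_0 \in Q_{c_0}$.  Choose $c_1$ with $C_{c_1} = C$, so that $Q_{c_1} = B'$.  If $c_n \to c$, then every Hausdorff limit of the cylinders $Q_{c_n}$ contains $q$ and is mapped onto $C_c$, so it lies in $Q_c$.

\emph{Case 2: both $f$ and $g$ copy until step times.}  After decreasing at most one of these two times, they correspond to the same time $t$ of $C$.  The maps $f$ and $g$ then induce isomorphisms from initial segments of $A$ and $B$ onto $G = C_{\leq t}$.  So we may assume that $A = G \times A'$, $B = G \times B'$, $f(c,a) = (c,f_c(a))$ and $g(c,b) = (c,g_c(b))$, where $f_c$ and $g_c$ are tame surjections onto $C_{\geq t}$.  Write $z = ((c_0,a_0),(c_0,b_0))$, and put $c_1 = c_0$ and $Q_c = B'$ for all $c$.

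In both cases the cylinders $Q_c$ of $B'$ have a common point.  The sets $\Psi_c = \Phi(f_c,g_c) \subseteq A' \times Q_c$ are continua by Lemma \ref{lem:pullback}, and they are the fibers of a closed set $\Psi \subseteq G \times A' \times B'$.  Fix $\delta > 0$.  The induction hypothesis applies to $f_c$ and $g_c$.  So for each $\zeta \in \Psi_c$ there is a tame pair whose coordinates map onto $A'$ and $Q_c$, and whose image lies in $N_\delta(\Psi_c)$ and comes within $\delta$ of $\zeta$.  We call it a \emph{local pair at $(c,\zeta)$}.

For each $c \in G$ choose an open neighborhood $U_c \subseteq N_\delta(c)$ such that $\Psi_{c'} \subseteq N_\delta(\Psi_c)$ for all $c' \in U_c$, and $U_c \cap \{c_0,c_1\} \subseteq \{c\}$.  Apply Lemma \ref{lem:comb} to a finite subcover, obtaining $k: G' \to G$ and sets $V_c$.  The nerve $\Gamma$ of the cover $\{V_c\}$ is a graph.  A partition of unity gives a map $\nu: G' \to \Gamma$ such that $\nu(\gamma)$ lies in the simplex spanned by those $c$ with $\gamma \in V_c$.

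To each vertex $c$ of $\Gamma$ assign a point $\zeta_c \in \Psi_c$, with $\zeta_{c_0} = (a_0,b_0)$, and a local pair at $(c,\zeta_c)$.  If $cc'$ is an edge, then $U_c$ meets $U_{c'}$, so the continua $\Psi_c$ and $\Psi_{c'}$ are less than $2\delta$ apart.  Hence we can pass from $\zeta_c$ to $\zeta_{c'}$ through finitely many points of $\Psi_c \cup \Psi_{c'}$, in steps shorter than $2\delta$.  Subdivide the edge accordingly, and assign to the new vertices local pairs at these points.  Give all the chosen local pairs a common domain $D'$.

For two adjacent vertices of the subdivision, the images of the local pairs are less than $4\delta$ apart.  Their first coordinates are both onto $A'$, and their second coordinates have nested images.  So we can apply Lemma \ref{lem:junction} along each edge of the subdivision, suitably oriented.  Composing with $\nu$, we obtain a continuous family of tame pairs $H_\gamma: \Omega \times D' \to A' \times B'$, $\gamma \in G'$, such that:
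\begin{enumerate}[label=(\alph*)]
\item $H_\gamma^1$ is onto $A'$, and the image of $H_\gamma^2$ contains some $Q_c$;
\item $(k(\gamma),H_\gamma(x)) \in N_{5\delta}(\Psi)$ for all $\gamma$ and $x$;
\item if $k(\gamma) = c_0$, then the image of $H_\gamma$ comes within $\delta$ of $(a_0,b_0)$, and if $k(\gamma) = c_1$, then $H_\gamma^2$ is onto $B'$.
\end{enumerate}
Here (c) holds because a point $\gamma$ with $k(\gamma) = c_i$ lies only in $V_{c_i}$.

Let $D = G' \times (\Omega \times D')$, and define
\[ h^1(\gamma,x) = (k(\gamma),H_\gamma^1(x)), \qquad
h^2(\gamma,x) = \begin{cases}
H_\gamma^2(x) & \textrm{in Case 1,} \\
(k(\gamma),H_\gamma^2(x)) & \textrm{in Case 2.}
\end{cases} \]
By (a), (c) and Lemma \ref{lem:tame}, these are tame surjections onto $A$ and $B$.  By (b), (c) and uniform continuity, the other two requirements hold if $\delta$ is small enough.
\end{proof}

For homogeneity we need one more construction, which controls the entire preimage of a point.

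\begin{lem}
\label{lem:pointed}
Let $g: B \to A$ be a tame surjection with $A$ non-degenerate.  Let $a \in A$ and $b \in B$ satisfy $d(a,g(b)) < \delta$.  Then there are tame surjections $h^1: D \to A$ and $h^2: D \to B$ such that $d(h^1, g \circ h^2) < 4\delta$, and $h^2(x) = b$ whenever $h^1(x) = a$.
\end{lem}

\begin{proof}
Choose times $t_- = t_0 < \cdots < t_M = t_+$ of $A$ such that
\begin{equation}
\label{eq:thin}
d(x *_{t_{j-1}} y, x *_{t_j} y) < \delta \quad \textrm{for all } x,y \in A \textrm{ and all } j .
\end{equation}
Choose cylinders $B = Q_0 \supset \cdots \supset Q_M = \{b\}$ with $g(Q_j) = [g(b)]_{t_j}$.  By downward induction we construct tame pairs $h_j$ whose coordinates map onto $[a]_{t_j}$ and $Q_j$, such that $d(h_j^1, g \circ h_j^2) < 4\delta$, and $h_j^2 = b$ wherever $h_j^1 = a$.  Then $h_0$ will prove the lemma.  Let $h_M$ be constant with value $(a,b)$.

Suppose $h_j$ is given.  Define a tame pair on $Q_{j-1}$ by $h'(y) = (a *_{t_j} g(y), y)$.  Its coordinates map onto $[a]_{t_j}$ and $Q_{j-1}$.  Since $g(y) = g(b) *_{t_{j-1}} g(y)$, it follows from \eqref{eq:metric} and \eqref{eq:thin} that $d(a *_{t_j} g(y), g(y)) < 2\delta$.  Give $h_j$ and $h'$ a common domain, and let $H_r$ be the homotopy from $h_j$ to $h'$ provided by Lemma \ref{lem:junction}, with $z_0 = (a,b)$ and $z_1 = h'(b)$.  These two points have equal second coordinates, and their first coordinates are less than $\delta$ apart.  Hence each value $(v,y)$ of $H_r$ either is a value of $h_j$ or satisfies $d(v,g(y)) < 3\delta$, and the latter always holds when $r = 1$.

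Let $G = A[t_{j-1},t_j]$, formed using the point $a$.  Choose $\eta > 0$ so that $d(h_j^1, g \circ h_j^2) < 4\delta - \eta$ and $G \not\subseteq N_\eta(a)$.  For $c \in G$ let $r(c) = \min\{1, d(c,a)/\eta\}$, and put
\[ h_{j-1}(c,x) = \big( c *_{t_j} H^1_{r(c)}(x), \ H^2_{r(c)}(x) \big) .\]
By Lemma \ref{lem:tame} this is a tame pair, and its coordinates map onto $[a]_{t_{j-1}}$ and $Q_{j-1}$.  For $v \in [a]_{t_j}$, the distance from $c *_{t_j} v$ to $v$ is less than $\delta$ by \eqref{eq:thin}, and by \eqref{eq:metric} it is less than $\eta$ when $r(c) < 1$.  Therefore $d(h_{j-1}^1, g \circ h_{j-1}^2) < 4\delta$.  Finally, if $h_{j-1}^1(c,x) = a$, then $c = a$ and $H_0^1(x) = a$, so $h_{j-1}^2(c,x) = H_0^2(x) = b$.
\end{proof}

\section{Generic sequences}
\label{sec:generic}

We now use amalgamation to build an inverse sequence which absorbs all tame surjections, and we show that its limit is unique.  The key point is that this absorbing property passes to every non-degenerate subcontinuum of the limit (Theorem \ref{thm:hereditary}).  For an inverse sequence $(E_n)$ we write $f_{n,m}: E_m \to E_n$ for the bonding maps, and $x_n$ for the $n$-th coordinate of a point $x$ of the limit.

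\begin{defn}[generic sequence]
\label{defn:generic}
An inverse sequence $(E_n)$ of non-degenerate members of $\cS$ and tame surjections is \emph{generic} if for each $n$, each tame surjection $g: B \to E_n$ and each $\e > 0$, there are $m > n$ and a tame surjection $h: E_m \to B$ with $d(g \circ h, f_{n,m}) < \e$.
\end{defn}

\begin{lem}
\label{lem:exists}
There is a generic sequence with $E_0 = \Omega$.
\end{lem}

\begin{proof}
Each $B \in \cS$ is a tame image of some $\Omega^l$, and spaces of maps between compact metric spaces are separable.  So for each $n$ it is enough to treat countably many triples $(n,g,\e)$: we let $g$ run through a countable dense set of tame surjections $\Omega^l \to E_n$ for each $l$, and $\e$ through the positive rationals.  Construct the sequence recursively, scheduling these tasks so that each $(n,g,\e)$ is treated at some stage $m \geq n$.  At that stage, Theorem \ref{thm:amalgam} and uniform continuity give tame surjections $h^1: D \to E_m$ and $h^2: D \to \Omega^l$ with $d(f_{n,m} \circ h^1, g \circ h^2) < \e$.  Put $E_{m+1} = D$ and $f_{m,m+1} = h^1$.
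\end{proof}

The next proof is a pointed version of the usual back-and-forth argument for inverse limits, which goes back to Mioduszewski \cite{mioduszewski63}.

\begin{thm}
\label{thm:unique}
Let $X$ and $X'$ be the limits of generic sequences $(E_n)$ and $(E'_n)$, and let $x \in X$ and $y \in X'$.  Then some homeomorphism of $X$ onto $X'$ takes $x$ to $y$.
\end{thm}

\begin{proof}
By a \emph{match from $X$ to $X'$} we mean a tame surjection $h: E_n \to E'_m$ together with a number $\delta > d(h(x_n),y_m)$.  It determines the set
\[ R(h,\delta) = \{(v,w) \in X \times X': d(h(v_n),w_m) \leq 6\delta\} ,\]
which is closed, full, and contains $(x,y)$.  Matches from $X'$ to $X$, and their sets in $X \times X'$, are defined symmetrically.  A match exists: apply genericity to the projection $E_0 \times E'_0 \to E_0$, compose the resulting map with the projection to $E'_0$, and take $\delta$ large.

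Given a match $(h,\delta)$ from $X$ to $X'$ and $\eta > 0$, we construct a match $(h',\delta')$ from $X'$ to $X$ such that $R(h',\delta') \subseteq R(h,\delta)$, and each set $\{v: (v,w) \in R(h',\delta')\}$ has diameter at most $\eta$.  Choose $n' \geq n$ and $\delta' > 0$ such that points of $X$ whose $n'$-th coordinates are at most $12\delta'$ apart are at most $\eta$ apart.  Let $g = h \circ f_{n,n'}$.  Decrease $\delta'$ so that $d(g(p),g(q)) < \delta$ whenever $d(p,q) \leq 6\delta'$.

Apply Lemma \ref{lem:pointed} to $g$, with $a = y_m$ and $b = x_{n'}$, to obtain $h^1: D \to E'_m$ and $h^2: D \to E_{n'}$.  By compactness there is $\e \in (0,\delta)$ such that $d(h^1(p),y_m) < \e$ implies $d(h^2(p),x_{n'}) < \delta'$.  By genericity there is a tame surjection $e: E'_{m'} \to D$ with $d(h^1 \circ e, f'_{m,m'}) < \e$.  Let $h' = h^2 \circ e$.  Then $(h',\delta')$ is a match from $X'$ to $X$, and $d(g \circ h', f'_{m,m'}) < 5\delta$.  Both required properties now follow from the choice of $\delta'$.

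Repeat this step in alternating directions, with $\eta \to 0$.  The intersection of the resulting decreasing sequence of sets is closed and full, contains $(x,y)$, and meets each horizontal and each vertical slice of $X \times X'$ in a single point.  It is the graph of the desired homeomorphism.
\end{proof}

\begin{thm}
\label{thm:hereditary}
Let $L$ be a non-degenerate subcontinuum of the limit of a generic sequence $(E_n)$, and let $L_n$ be its projection to $E_n$.  Then each $L_n$ is a cylinder, and after its finitely many degenerate terms are discarded, the sequence $(L_n)$ is generic.
\end{thm}

\begin{proof}
Points are cylinders, so fix $n$ with $L_n$ non-degenerate.  Let $P$ be the smallest cylinder containing $L_n$, and let $t_0$ be its time.  Let $o \in P$ and $t > t_0$.  Since $L_n$ meets two different $t$-cylinders, there is a map $\beta: E_n \to [0,1]$, constant on $t$-cylinders, which equals $0$ near one point of $L_n$ and $1$ near another.  Let $k: E' \to E_n$ and $\chi$ be given by Lemma \ref{lem:barrier}.  For $\e > 0$, choose $h: E_m \to E'$ with $d(k \circ h, f_{n,m}) < \e$.  If $\e$ is small, then $\chi$ takes both values $\pm 1$ on the continuum $h(L_m)$, so it has a zero there.  The image of this zero under $k$ is a point $v \in N_\e(L_n)$ with $v = v *_t o$.  Letting $\e \to 0$ and then $t \to t_0$, we find $v \in L_n$ with $v = v *_{t_0} o$.  As $v$ and $o$ lie in the same $t_0$-cylinder, this says that $v = o$.  Hence $L_n = P$.

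So $(L_n)$ is a sequence of members of $\cS$ and tame surjections.  Keep $n$, $t_0$ and $o$ as above, let $g: B \to L_n$ be a tame surjection, and let $\e > 0$.  Choose $t > t_0$ so that $d(v, o *_t v) < \frac{\e}{3}$ for all $v \in L_n$.  Let $G = (E_n)_{\leq t}$.  By Lemma \ref{lem:tame}(c),
\[ \hat{g}: G \times B \to E_n, \qquad \hat{g}(c,b) = c *_t g(b), \]
is a tame surjection.  Choose a tame surjection $h: E_m \to G \times B$ such that $\hat{g} \circ h$ is within $\frac{\e}{3}$ of $f_{n,m}$, and so close to it that $\hat{g}(h(L_m))$ meets two different $t$-cylinders.  Then the cylinder $h(L_m)$ has non-degenerate projection to $G$, so it is of the form $P' \times B$.  Therefore $h' = \pi_2 \circ h|_{L_m}$ is a tame surjection of $L_m$ onto $B$.

For $v \in L_m$ we have $o *_t g(h'(v)) = o *_t \hat{g}(h(v))$, and by \eqref{eq:metric} this point is within $\frac{\e}{3}$ of $o *_t f_{n,m}(v)$.  Both $g(h'(v))$ and $f_{n,m}(v)$ lie in $L_n$, so by the choice of $t$ they are less than $\e$ apart.
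\end{proof}

\section{Proof of main result}
\label{sec:main}

It remains only to combine Theorems \ref{thm:model}, \ref{thm:unique} and \ref{thm:hereditary}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exists} there is a generic sequence $(E_n)$ with $E_0 = \Omega$.  Its limit $X$ is a non-degenerate continuum.  Each non-degenerate subcontinuum $L$ of $X$ is the inverse limit of its projections $L_n$, and hence is the limit of a generic sequence by Theorem \ref{thm:hereditary}.  So (1) follows from Theorem \ref{thm:unique}.

By Theorem \ref{thm:model}, each set $(f_{0,n} \times f_{0,n})^{-1}(Z)$ is a continuum.  Hence so is the inverse limit of these sets, which is
\[ \{(x,x') \in X \times X: (x_0,x'_0) \in Z\} .\]
This continuum is full and misses the diagonal, because $Z$ has these properties and $X$ projects onto $\Omega$.  This proves (2).

Thus $X$ has positive span, so it is not arc-like \cite{lelek64}, and is neither an arc nor a pseudo-arc.  By (1) it is homogeneous and hereditarily equivalent.  Every hereditarily equivalent continuum is tree-like \cite{cook70}.  In particular $X$ is one-dimensional, so it embeds in $\mathbb{R}^3$ by the Menger--N\"{o}beling theorem \cite{engelking78}.
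\end{proof}

\end{document}
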